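# Affine ıquantum groups of type ADE and the K-theory of σ-quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We realize the split affine ıquantum groups of all ADE types, and the quasi-split ones of types $A_{2n-1}$, $D_n$, $E_6$, by Hecke correspondences on σ-quiver varieties. The homomorphisms are defined without localization and are jointly injective. This answers a question of Su and Wang.

## 1. Introduction

Nakajima [N01] realized the quantum loop algebras of type ADE in the equivariant K-theory of quiver varieties. Su and Wang [SW, §1.4] ask whether the quasi-split affine ıquantum groups of type ADE have a similar realization, on varieties such as Y. Li's σ-quiver varieties [Li].

**Previous results.**

* To our knowledge, such realizations were known only in type AIII. They use isotropic flags: see Su–Wang [SW] for $A_{2n-1}$, Luo–Su–Xu [LSX] for $A_{2n}$ and for $A_{2n-1}$ without localization, and [Ex] for unequal parameters. A different approach, to shifted algebras via Coulomb branches, is in [CB].
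* Li [Li] used stable envelopes to make coideal subalgebras of Yangians act on the cohomology of σ-quiver varieties. Nakajima [N25] showed that this needs a compatible polarization, which he did not find in types $E_7$, $E_8$, or for the nontrivial involutions of $D_n$, $E_6$. He identified the algebras in type A and left K-theory open.
* Appel, Li, Przeździecki and Vlaar [ALPV], following Lu–Pan [LP], expressed the ıquantum currents through ordinary Drinfeld currents. Their formula has poles and defines modules under a genericity condition.

**Main result.** Let $I$ be a Dynkin diagram of type ADE, and let $\tau$ be a diagram automorphism with $\tau^2=1$ that fixes a vertex. Let $\mathbf U^\imath$ be the corresponding affine ıquantum group (§2). For $u\in\mathbb N^I$, let $M^\sigma$ be the σ-quiver variety with framing $u+\tau(u^*)$, where $*=-w_0$ (§4). It carries an action of a torus $\mathbb T$, and has a Steinberg variety $Z$ and a central fibre $\mathfrak L$. Put
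$$R=\mathbb C[X^*(\mathbb T)\otimes\mathbb Q][(q-q^{-1})^{-1}],\qquad \mathbb F=\operatorname{Frac}R,\qquad K(X)=K^{\mathbb T}(X)\otimes_{R(\mathbb T)}R .$$
Fractional characters serve only to take square roots.

**Theorem.**

1. Formulas (4.3) define an algebra homomorphism
$$\Psi_u:\mathbf U^\imath\longrightarrow\mathbb C(q)\otimes_{\mathbb C[q^{\pm1}]} K(Z)/\text{torsion}.$$
2. $K(M^\sigma)$ and $K(\mathfrak L)$ are free $R$-modules on which the relations of $\mathbf U^\imath$ hold. Their rank is the dimension of Nakajima's standard module of highest weight $u$. So they specialize to finite-dimensional representations at every point of $\mathbb T$ with $q^2\ne1$.
3. The image of $\Psi_u$ spans $K(Z)\otimes_R\mathbb F$.
4. $\bigcap_u\ker\Psi_u=0$.

The only pair $(I,\tau)$ left out is $A_{2n}$ with $\tau\neq1$, for which a homomorphism is given in [LSX]. Our framings include those of [SW] and of the appendix of [LSX]. We make no claim about framings that are not of the form $u+\tau(u^*)$.

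**Method.** The key idea comes from the appendix of [LSX]. In an even-dimensional orthogonal space, a hyperplane of a Lagrangian subspace lies in exactly one other Lagrangian subspace. This makes the correspondence at a $\tau$-fixed vertex closed.

We apply this idea to self-dual vector bundles on a resolved Kleinian singularity. A modification of such a bundle along an exceptional curve lies in exactly one other self-dual bundle. This gives smooth proper Hecke correspondences in every type. Pfaffians and Mumford's mod 2 invariant supply the twists and signs. We then check the relations on a torus fixed locus, which is an ordinary quiver variety.

## 2. The algebra

Let $(c_{ij})$ be the Cartan matrix of $I$. Write $I=I_+\sqcup I_0\sqcup I_-$, where $I_0$ is the set of fixed vertices, $\tau I_+=I_-$, and no edge joins $I_+$ to $I_-$. Put $\eta_i=1$ for $i\in I_0$ and $\eta_i=0$ otherwise.

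We write $\delta(z)=\sum_{n\in\mathbb Z}z^n$, $[2]=q+q^{-1}$, $[a,b]_t=ab-tba$ and $\operatorname{Sym}f(w_1,w_2)=f(w_1,w_2)+f(w_2,w_1)$. For series $x_i(z)$ set
$$\mathbb Q_{ij}=(q^{c_{ij}}z-w)x_i(z)x_j(w)+(q^{c_{ij}}w-z)x_j(w)x_i(z),$$
$$\mathbb S_{ij}=\operatorname{Sym}\big(x_i(w_1)x_i(w_2)x_j(z)-[2]x_i(w_1)x_j(z)x_i(w_2)+x_j(z)x_i(w_1)x_i(w_2)\big).$$
The *homogeneous relations* are:

**(H1)** $\mathbb Q_{ij}=0$, and $[x_i(z),x_j(w)]=0$ if $c_{ij}=0$.

**(H2)** $\mathbb S_{ij}=0$ if $c_{ij}=-1$.

We use the Drinfeld presentation of [LW, LWZ], in the form recalled in [LSX, Appendix]. We set its central element $C$ equal to $1$ and specialize the other central elements as in (R1). Thus $\mathbf U^\imath$ is the $\mathbb C(q)$-algebra generated by $\mathbb K_i^{\pm1}$ and the coefficients of
$$B_i(z)=\sum_{r\in\mathbb Z}B_{i,r}z^r,\qquad \Theta_i(z)=1+(q-q^{-1})\sum_{m>0}\Theta_{i,m}z^m .$$
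The relations, with $x_i=B_i$, are as follows.

**(R1)** The $\mathbb K_i$ and $\Theta_{j,m}$ all commute. Moreover $\mathbb K_i=-q$ if $\tau i=i$, and $\mathbb K_i\mathbb K_{\tau i}=1$ otherwise.

**(R2)** $\mathbb K_iB_j(w)=q^{c_{\tau i,j}-c_{ij}}B_j(w)\mathbb K_i$, and
$$B_j(w)\Theta_i(z)=\frac{(1-q^{c_{ij}}z/w)(1-q^{-c_{\tau i,j}}zw)}{(1-q^{-c_{ij}}z/w)(1-q^{c_{\tau i,j}}zw)}\,\Theta_i(z)B_j(w).$$

**(R3)** (H1) holds for $j\neq\tau i$, and (H2) holds for $\tau i\ne i$.

**(R4)** If $\tau i\neq i$, then
$$[B_i(z),B_{\tau i}(w)]=\frac{\delta(zw)}{q-q^{-1}}\big(\mathbb K_{\tau i}\Theta_i(z)-\mathbb K_i\Theta_{\tau i}(w)\big).$$

**(R5)** If $\tau i=i$, then
$$\mathbb Q_{ii}=\frac{\delta(zw)\mathbb K_i}{q-q^{-1}}\big((z-q^{-2}w)\Theta_i(w)+(w-q^{-2}z)\Theta_i(z)\big).$$

**(R6)** If $\tau i=i$ and $c_{ij}=-1$, then
$$\mathbb S_{ij}=-\frac{\delta(w_1w_2)\mathbb K_i}{q-q^{-1}}\operatorname{Sym}\frac{[2]zw_1^{-1}[\Theta_i(w_2),B_j(z)]_{q^{-2}}+(1+w_2/w_1)[B_j(z),\Theta_i(w_2)]_{q^{-2}}}{1-q^2w_2/w_1}.$$

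## 3. Quiver varieties

### 3.1. Framed bundles

Let $\Gamma\subset SL_2(\mathbb C)$ correspond to $I$. Let $S\to\mathbb C^2/\Gamma$ be the minimal resolution, with exceptional curves $C_i$. Let $\bar S=S\cup\ell$ be the orbifold compactification that agrees with $[\mathbb P^2/\Gamma]$ near $\ell=[\mathbb P^1/\Gamma]$.

A *framed bundle* is a vector bundle $E$ on $\bar S$ with an isomorphism $E|_\ell\cong\mathcal O\otimes W$, where $W$ is a representation of $\Gamma$. Restriction to $\ell$ and Serre duality give
$$H^0(E(-\ell))=H^2(E(-\ell))=0,\qquad H^1(E(-2\ell))=H^1(E(-\ell)).\tag{3.1}$$
In particular, framed bundles have no nontrivial automorphisms.

The group $\mathbb C^*$ acts by dilation, with $K_S=q^{-2}\mathcal O$. Put $\mathcal S_i=qK_{C_i}^{1/2}\cong\mathcal O_{C_i}(-1)$, and define the equivariant class $X_i(E)=\chi(E,\mathcal S_i)$. Adjunction and Serre duality give $\mathcal Ext^1(\mathcal S_i,\mathcal O)=\mathcal S_i$, $\operatorname{Ext}^1(\mathcal S_i,\mathcal S_i)=0$, and
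$$\chi(\mathcal S_i,\mathcal S_i)=1+q^2,\qquad \chi(\mathcal S_i,E)=-\chi(\mathcal S_i\otimes E)=q^2X_i(E)^\vee.\tag{3.2}$$

We use the standard monad description of quiver varieties [KN, N07, KV].

**Fact 3.1.** Let $W$ have no trivial summand, and let $w\in\mathbb N^I$ be its multiplicity vector.

* The finite type quiver variety $M(W)=\bigsqcup_v\mathfrak M(v,w)$ is the fine moduli space of $W$-framed bundles with $H^1(E(-\ell))=0$. Its tangent space at $E$ is $H^1(\mathcal End\,E(-\ell))$.
* Nakajima's Hecke correspondence $P_i$ parametrizes pairs $E_-\subset E_+$ with $E_+/E_-\cong\mathcal S_i$. The universal quotient is $\mathcal S_i\boxtimes L$ for a line bundle $L$.
* The tautological bundles, twisted by a common power of $q$, satisfy
$$\chi(\mathcal S_i,E)=(1+q^2)V_i-qW_i-q\sum_{c_{ij}=-1}V_j.\tag{3.3}$$

Here $H^1(E(-\ell))$ is the space at the affine vertex, so our condition deletes that vertex. It also forces a framed torsion-free sheaf to be locally free, since $H^0(E^{\vee\vee}/E)$ injects into it. The last two statements hold because the monad is exact in the quiver data and sends the simple module at $i$ to $\mathcal S_i$.

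The projections $p_\pm:P_i\to M(W)$ are proper. Their relative tangent classes are
$$T_{p_+}=LX_i(E_+)-1,\qquad T_{p_-}=-q^2L^{-1}X_i(E_-)^\vee-1.\tag{3.4}$$

### 3.2. Symmetrized pushforward

Let $X$ be a smooth $\mathbb T$-variety. Restriction identifies $K(X)\otimes\mathbb F$ with $K(X^{\mathbb T})\otimes\mathbb F$. On a fixed component, the class of a line bundle is a character times a unipotent element. It therefore has a canonical square root.

As in Okounkov's symmetrized formalism [Ok], for a class $N=\sum\pm x$ with no trivial weights put
$$\langle N\rangle=\prod(x^{1/2}-x^{-1/2})^{\pm1}.$$
Then $\langle N^\vee\rangle=(-1)^{\operatorname{rk}N}\langle N\rangle$.

For a proper map $f:X\to Y$ of smooth varieties put $f_!\alpha=f_*(\alpha\,(\det T_f)^{-1/2})$. Let $A\subset \mathbb T$ be a subtorus, and let $N_X,N_Y$ be the normal bundles of its fixed loci. The localization formula reads
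$$(f_!\alpha)|_{Y^A}=(f^A)_!\big(\alpha|_{X^A}\,\langle f^*N_Y-N_X\rangle\big).\tag{3.5}$$

### 3.3. Nakajima's theorem

Fix a framing $U$ with multiplicity vector $u$. Let $T$ be a maximal torus of $\operatorname{Aut}_\Gamma U$, let $\mathbb T=T\times\mathbb C^*$, and let $\mathbb V=K(M(U))\otimes\mathbb F$. On $M(U)$ put $r_i=\operatorname{rk}X_i=\sum_jc_{ij}v_j-u_i$, and
$$\psi_i(z)=\frac{\langle q^{-2}zX_i\rangle}{\langle zX_i\rangle}=q^{r_i}\frac{\Lambda_{-q^{-2}z}X_i}{\Lambda_{-z}X_i},\qquad g_{ij}(x)=\frac{x-q^{c_{ij}}}{q^{c_{ij}}x-1}.$$
For a rational function $h$, let $h^0$ and $h^\infty$ be its expansions at $0$ and $\infty$. Put $[h]=h^\infty-h^0$.

**Theorem 3.2 (Nakajima).** Let $n_i=\mathrm{const}+\sum_ja_{ij}v_j$ be functions with values in $\mathbb Z/2$, such that $a_{ii}=0$ and $a_{ij}+a_{ji}=c_{ij}$. Define operators on $\mathbb V$ by
$$e_i(z)=(-1)^{n_i}p_{+!}\,\delta(z/L)\,p_-^*,\qquad f_i(z)=(-1)^{n_i+r_i}p_{-!}\,\delta(z/L)\,p_+^*.$$
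Then the $e_i(z)$ satisfy (H1) and (H2), and so do the $f_i(1/z)$. Moreover,
$$\psi_i(z)e_j(w)=g_{ij}(z/w)e_j(w)\psi_i(z),\qquad \psi_i(z)f_j(w)=g_{ij}(w/z)f_j(w)\psi_i(z),\tag{3.6}$$
$$[e_i(z),f_j(w)]=\delta_{ij}\,\delta(z/w)\,\frac{[\psi_i](z)}{q-q^{-1}}.\tag{3.7}$$

This is [N01, Theorem 9.4.1] in the form [VV, (6.2), Remark 6.3], and the normalizations match as follows. In the notation of [VV], $\mathcal F^i=-X_i^\vee$. By (3.4), conjugation by $\det(\sum_i V_i^\vee\otimes\mathcal F^{i+})^{1/2}$ takes
$$e_i(qz),\ f_i(qz),\ \psi_i(qz)\quad\text{to}\quad \sum_r x^-_{ir}z^{-r},\ -\sum_r x^+_{ir}z^{-r},\ k_i(z),$$
up to replacing the $n_i$ by other affine functions with the same $a_{ij}+a_{ji}$. Such a replacement is conjugation by $(-1)^{Q(v)}$, for an integer-valued quadratic polynomial $Q$.

## 4. Hecke correspondences on σ-quiver varieties

### 4.1. The involution

If $\tau=1$, put $\iota=\mathrm{id}_{\bar S}$ and $\varepsilon=1$.

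If $\tau\neq1$, put $\varepsilon=-1$. In this case $\Gamma$ has index two in a binary dihedral group (types $A_{2n-1}$, $D_n$) or in the binary octahedral group (type $E_6$). The quotient group acts on $\bar S$ by an involution $\iota$.

In all cases $\iota$ preserves the symplectic form, commutes with $\mathbb C^*$, and maps $C_i$ to $C_{\tau i}$.

Put $E^\sigma=\iota^*E^\vee$, and use the same notation for framings. By (3.1), this operation preserves the condition $H^1(E(-\ell))=0$. By (3.2),
$$X_i(E^\sigma)=-q^2X_{\tau i}(E)^\vee.\tag{4.1}$$
Call a pairing on $E\otimes\iota^*E$ *$\varepsilon$-symmetric* if $(s,\iota^*t)=\varepsilon\,\iota^*(t,\iota^*s)$.

Let $W=U\oplus U^\sigma$, with its hyperbolic $\varepsilon$-symmetric pairing. Then $\sigma$ is a $\mathbb T$-equivariant involution of $M(W)$. Its smooth fixed locus $M^\sigma$ parametrizes the bundles to which this pairing extends as a perfect pairing. The extension is unique and $\varepsilon$-symmetric. Let $\pi:M^\sigma\to M_0$ be the projective map to the affine quiver variety, and put
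$$Z=M^\sigma\times_{M_0}M^\sigma,\qquad \mathfrak L=\pi^{-1}(0).$$

Duality is Lusztig's opposition and $\iota^*$ is the diagram automorphism, so $M^\sigma$ is a σ-quiver variety of [Li]; see [N03, N25]. Our proofs do not use this identification. For $\tau=1$, the points of $M^\sigma$ are framed orthogonal bundles.

**Lemma 4.1.** If $\tau i=i$, every isomorphism $m:\mathcal S_i\otimes_{\mathcal O_{C_i}}\iota^*\mathcal S_i\to K_{C_i}$ is $\varepsilon$-symmetric.

*Proof.* The transpose of $m$ is a scalar multiple of $m$. Evaluating at a fixed point of $\iota$ on $C_i$ shows that the scalar is the eigenvalue of $\iota$ on the cotangent line there. A nontrivial symplectic involution of a connected surface has differential $-1$ at its fixed points. ∎

### 4.2. The correspondences

Let $Y_i$ be the scheme of triples $E\supset E''\subset E'$ in $M(W)$ with $E/E''\cong\mathcal S_i$ and $E'/E''\cong\mathcal S_{\tau i}$. If $\tau i=i$, we also require these two line subbundles of $E''(C_i)|_{C_i}$ to be everywhere independent. So $Y_i$ is open in $P_i\times_{M(W)}P_{\tau i}$, and equals it if $\tau i\ne i$.

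Locally on $S$, there is a basis $b_1,b_2,\dots$ of $E$ such that $tb_1,\,t'^{-1}b_2,\,b_3,\dots$ is a basis of $E'$. Here $t,t'$ are local equations of $C_i,C_{\tau i}$. It follows that $E''=E\cap E'$, and that $(E,E')\mapsto(E^\sigma,E'^\sigma)$ is an involution of $Y_i$. Define
$$H_i=Y_i^\sigma,\qquad p(E,E')=E,\qquad p'(E,E')=E'.$$
Then $(p,p')$ maps $H_i$ to $Z$. Define $L$ on $H_i$ by $E/E''=\mathcal S_i\boxtimes L$. Self-duality gives $E'/E''=\mathcal S_{\tau i}\boxtimes L^{-1}$.

**Proposition 4.2.** The variety $H_i$ is smooth, with tangent space $H^1(\mathfrak g(-\ell))^\sigma$, where $\mathfrak g=\mathcal End\,E\cap\mathcal End\,E'$. The maps $p,p':H_i\to M^\sigma$ are proper.

*Proof.* By the local form, deformations of $(E,E')$ are locally trivial and the sheaf $\mathfrak g$ of infinitesimal automorphisms is locally free. Framed deformations are classified by $H^1(\mathfrak g(-\ell))$, and obstructions lie in $H^2(\mathfrak g(-\ell))$. The latter vanishes by (3.1). Hence $Y_i$ and $H_i$ are smooth.

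Properness is clear if $\tau i\neq i$. Suppose $\tau i=i$. Take $(E''\subset E)\in P_i$ with $E\in M^\sigma$, and put $\tilde E=E''^\sigma\supset E$. Then $\tilde E/E\cong\mathcal S_i$. Since $\operatorname{Ext}^1(\mathcal S_i,\mathcal S_i)=0$, we get $\tilde E/E''=\mathcal S_i\otimes G$ with $\dim G=2$.

The pairing on $E$ induces a perfect $\varepsilon$-symmetric pairing
$$(\tilde E/E'')\otimes\iota^*(\tilde E/E'')\to\mathcal O(C_i)/\mathcal O\cong K_{C_i}.$$
The last isomorphism is $\iota$-equivariant because $\iota$ is symplectic. By Lemma 4.1, this pairing is $m$ tensored with a nondegenerate *symmetric* form on $G$.

Lines in $G$ give bundles between $E''$ and $\tilde E$, and $\sigma$ acts on them by orthogonal complement. There are exactly two isotropic lines. One gives $E$; let $E'$ be the bundle given by the other. Since $\tilde E$ is locally free, $\mathcal S_i\otimes G$ is a subbundle of $E''(C_i)|_{C_i}$. Thus $(E,E')\in H_i$.

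This construction works in families, and every point of $H_i$ arises from it. So $H_i$ is the image, over $M^\sigma$, of the proper $M^\sigma$-scheme $p_+^{-1}(M^\sigma)$. Hence $p$ is proper, and so is $p'$ by symmetry. ∎

### 4.3. Twists and signs

**Lemma 4.3.** Let $\tau i=i$. Then $h_i(E)=\dim\operatorname{Hom}(E,\mathcal S_i) \bmod 2$ is locally constant on $M^\sigma$, and $\det X_i$ is a square in $\operatorname{Pic}M^\sigma$.

*Proof.* We have $R\operatorname{Hom}(E,\mathcal S_i)=R\Gamma(C_i,\mathcal G)$ with $\mathcal G=E^\vee\otimes\mathcal S_i$. By Lemma 4.1, there is a perfect symmetric pairing $\mathcal G\otimes\iota^*\mathcal G\to K_{C_i}$.

Let $\varpi:C_i\to\bar C=C_i/\langle\iota\rangle$ be the quotient map. Composing with the trace makes $\varpi_*\mathcal G$ a bundle with a nondegenerate $K_{\bar C}$-valued symmetric form. In a family of such bundles, $h^0 \bmod 2$ is locally constant [Mu], and the determinant of cohomology has a Pfaffian square root [LS, §7]. ∎

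On $M^\sigma$ put
$$D=\det\Big(\sum_{j\in I_+}W_j^\vee\otimes V_j+\sum_{j\to k}V_j^\vee\otimes V_k\Big).$$
The second sum runs over the edges meeting $I_+$, oriented arbitrarily. In split type $D$ is trivial. On $H_i$ put
$$\mathcal T_i=LX_i(E)-1+\eta_iq^2L^2.$$

**Lemma 4.4.** The line bundle $(\det\mathcal T_i)^{-1}\otimes p^*D\otimes p'^*D^{-1}$ has a square root $\mathcal N_i$ on $H_i$.

*Proof.* Work in $\operatorname{Pic}H_i$ modulo squares. We have $V_j(E)-V_j(E')=\delta_{ij}L-\delta_{\tau i,j}L^{-1}$. Put $D'=p^*D\otimes p'^*D^{-1}$.

* If $i\in I_+$, then $D'\equiv\det(LX_i)$ by (3.3).
* If $i\in I_-$, then $D'\equiv\det(L^{-1}X_{\tau i})$, which is $\det(LX_i)$ by (4.1).
* If $i\in I_0$, then $D'$ is a product of factors $\det(V_j^\vee\otimes(L-L^{-1}))^{\pm1}=L^{\pm2v_j}$. Also $\operatorname{rk}X_i=0$, so $\det\mathcal T_i\equiv\det X_i$ is a square by Lemma 4.3. ∎

A line bundle on a smooth variety can be linearized for a torus, uniquely up to a character on each component. We twist $\mathcal N_i$ by fractional characters so that it is an equivariant square root. It then defines a class in $K(H_i)$.

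Choose $o:I\to\mathbb Z/2$ taking different values on adjacent vertices. If $\tau\neq1$, exactly one vertex of $I_0$ is adjacent to $I_+$, and we require $o=1$ there. Define locally constant functions $M^\sigma\to\mathbb Z/2$ by
$$n_i=\begin{cases}o(i)\,h_i,& i\in I_0,\\ o(i)\operatorname{rk}X_i,& i\in I_+,\\ (1+o(i))\operatorname{rk}X_i,& i\in I_-.\end{cases}\tag{4.2}$$

**Definition of $\Psi_u$.** The generators go to the following classes in $K(Z)$, the last two supported on the diagonal:
$$\begin{aligned}B_{i,r}&\mapsto(p,p')_*\big((-1)^{p^*n_i}L^{-r}\otimes\mathcal N_i\big),\\ \mathbb K_i&\mapsto-q^{\eta_i-\operatorname{rk}X_i},\\ \Theta_i(z)&\mapsto\Big(\frac{1-z^2}{1-q^{-2}z^2}\Big)^{\eta_i}\frac{\Lambda_{-q^{-2}z}X_i}{\Lambda_{-z}X_i}.\end{aligned}\tag{4.3}$$
From now on $B_i,\mathbb K_i,\Theta_i$ also denote these classes.

## 5. Restriction to an ordinary quiver variety

Let $A\subset T$ be the group of scalars on $U$. Then $M(W)^A=M(U)\times M(U^\sigma)$, and $\sigma$ exchanges the factors. Hence $F\mapsto F\oplus F^\sigma$ identifies $M(U)$ with $(M^\sigma)^A$.

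The normal bundle of this fixed locus is $N^+\oplus N^-$, with $A$-weights $\pm2$. On the summand $F\otimes\iota^*F$ of $\mathcal End(F\oplus F^\sigma)$, the involution $\sigma$ acts as $-\varepsilon$ times the flip $s\otimes\iota^*t\mapsto t\otimes\iota^*s$. Therefore
$$N^+(F)=H^1\big(F\otimes\iota^*F(-\ell)\big)^{\mathrm{flip}=-\varepsilon},\qquad N^-(F)=q^2N^+(F)^\vee .$$
The second formula follows from Serre duality and (3.1).

**Lemma 5.1.** The fixed locus $H_i^A$ is the disjoint union of two ordinary Hecke correspondences for $M(U)$. Writing $E=F\oplus F^\sigma$ and $E'=F'\oplus F'^\sigma$, they are

* $P_i$, with $(F,F')=(F_+,F_-)$;
* $P_{\tau i}$, with $(F,F')=(F_-,F_+)$.

On the second, $L$ is the inverse of the tautological line bundle of $P_{\tau i}$. On both, the normal bundle in $H_i$ is $N^+(F_-)\oplus N^-(F_+)$.

*Proof.* At an $A$-fixed point, each of $E/E''$ and $E'/E''$ belongs to one of the two summands. If both belonged to the same summand, the other summand would be unchanged. Then so would its dual, contradicting $E\ne E'$. This leaves the two cases listed, and each such pair gives a point of $H_i^A$.

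Since $F_-\subset F_+$, the part of $\mathfrak g$ of weight $2$ is $F_-\otimes\iota^*F_-$. The part of weight $-2$ is $F_+^\vee\otimes\iota^*F_+^\vee$. Now apply Proposition 4.2. ∎

**Lemma 5.2.** On $P_i$ we have
$$N^+(F_+)-N^+(F_-)=q^2LX_{\tau i}(F_+)^\vee-\eta_iq^2L^2.$$

*Proof.* Put $\mathcal S=F_+/F_-$ and $Q=(F_+\otimes\iota^*F_+)/(F_-\otimes\iota^*F_-)$. By (3.1), the left side is $-\chi(Q)^{\mathrm{flip}=-\varepsilon}$. A local basis gives an exact sequence, with underived tensor products,
$$0\to\mathcal S\otimes\iota^*\mathcal S(-C_i)\to Q\to(\mathcal S\otimes\iota^*F_+)\oplus(F_+\otimes\iota^*\mathcal S)\to\mathcal S\otimes\iota^*\mathcal S\to0.$$
The last map is the difference of the two projections, so it anticommutes with the flip. The other maps commute with it.

The flip exchanges the two direct summands. They contribute $\chi(\mathcal S\otimes\iota^*F_+)=-q^2LX_{\tau i}(F_+)^\vee$ to $\chi(Q)^{\mathrm{flip}=-\varepsilon}$. If $\tau i\neq i$, the outer terms vanish and we are done.

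If $\tau i=i$, the outer terms are $\mathcal O_{C_i}$ and $K_{C_i}$, up to twists pulled back from $P_i$. By Lemma 4.1, the flip acts by $\varepsilon$ on the cohomology of both. So the left term contributes nothing. The right term contributes $-\chi(\mathcal S\otimes\iota^*\mathcal S)=q^2L^2$. ∎

On $M(U)$ we have $\operatorname{rk}X_i(E)=r_i-r_{\tau i}$. For $i\in I_0$, Serre duality on $C_i$ gives $h_i\equiv r_i$. So the functions (4.2) restrict to affine functions of $v$, with coefficients
$$a_{ij}=o(i)c_{ij},\qquad o(i)(c_{ij}+c_{\tau i,j}),\qquad(1+o(i))(c_{ij}+c_{\tau i,j})$$
for $i$ in $I_0$, $I_+$, $I_-$ respectively.

These satisfy $a_{ii}=0$ and $a_{ij}+a_{ji}=c_{ij}$. For $i\in I_0$ and $j\notin I_0$ this follows from the normalization of $o$. In the other cases it follows because $o$ is a $\tau$-invariant two-colouring. We use these $n_i$ in Theorem 3.2. Note also that
$$n_i+r_i=n_{\tau i}+r_{\tau i}\quad\text{in }\mathbb Z/2.\tag{5.1}$$

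Put
$$\rho_i(z)=\Big(\frac{q(z^2-1)}{q^2-z^2}\Big)^{\eta_i},\qquad\Phi_i(z)=\psi_i(z)\psi_{\tau i}(1/z).$$

**Proposition 5.3.** Consider the isomorphism $K(M^\sigma)\otimes\mathbb F\to\mathbb V$ given by $\alpha\mapsto\langle N^+\rangle^{-1}D^{-1/2}\alpha|_{M(U)}$. Under it, the classes (4.3) act by
$$B_i(z)=e_i(z)+\rho_i(z)f_{\tau i}(1/z)\psi_i(z),\tag{5.2}$$
$$\mathbb K_i=-q^{\eta_i}\Phi_i(0)^{-1},\qquad\Theta_i(z)=\Big(\frac{1-z^2}{1-q^{-2}z^2}\Big)^{\eta_i}\frac{\Phi_i^0(z)}{\Phi_i(0)}.\tag{5.3}$$

*Proof.* By (4.1), $X_i(E)=X_i(F)-q^2X_{\tau i}(F)^\vee$. This gives (5.3).

Let $\Delta=N^+(F_+)-N^+(F_-)$. We first check that $T_p$ and $\mathcal T_i$ agree on $H_i^A$. On $P_i$, formula (3.4) and Lemmas 5.1 and 5.2 give $T_p=T_{p_+}-\Delta=\mathcal T_i$. On $P_{\tau i}$ they give
$$\Delta=q^2L^{-1}X_i(F')^\vee-\eta_iq^2L^{-2},$$
$$T_p=T_{p_-}+q^2\Delta^\vee=-q^2LX_{\tau i}(F)^\vee-1+LX_i(F')-\eta_iL^2 .$$
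This equals $\mathcal T_i$, because $X_i(F')=X_i(F)+\eta_i(1+q^2)L$. Hence, after localization,
$$B_i(z)=D^{1/2}(-1)^{n_i}p_!\,\delta(z/L)\,p'^*D^{-1/2}.$$

Apply (3.5) and conjugate by $\langle N^+\rangle$. Each part of $H_i^A$ acquires the factor $\langle N^-(F)+N^+(F')-N_{H_i}\rangle$, where $N_{H_i}$ is its normal bundle.

On $P_i$ this factor is $1$, and we obtain $e_i(z)$. On $P_{\tau i}$ it is $\langle\Delta-q^2\Delta^\vee\rangle$. In the presence of $\delta(z/L)$ we may replace $L$ by $z$, and the factor becomes
$$\frac{\langle q^2z^{-1}X_i(F')^\vee\rangle}{\langle zX_i(F')\rangle}\Big(\frac{\langle z^2\rangle}{\langle q^2z^{-2}\rangle}\Big)^{\eta_i}=(-1)^{r_i}\rho_i(z)\,\psi_i(z)|_{F'} .$$
By (5.1), this gives the second term of (5.2). ∎

## 6. The relations

Formula (5.2) is of the kind found algebraically in [ALPV]; see also [LP]. Up to normalization, the next proposition is due to those authors. We prove it directly for the constants that the geometry produces.

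**Proposition 6.1.** The operators (5.2) and (5.3) satisfy (R1)–(R6).

*Proof.* Let $\Sigma_\pm\subset\mathbb F^*$ be the set of characters of $A$-weight $\pm1$. Write $B_i=B_i^++B_i^-$ for the two terms of (5.2). Then $B_i^\pm(z)$ is a finite combination of derivatives of $\delta(z/y)$ with $y\in\Sigma_\pm$. It may therefore be multiplied by any rational function that is regular on $\Sigma_\pm$.

The zeros and poles of $\psi_i$ lie in $\Sigma_+$. The function $g_{ij}(z/w)$ is regular when $z,w$ have opposite $A$-weights. The function $g_{ij}(1/(zw))$ is regular when they have equal $A$-weights.

If the poles of $h$ lie in $\Sigma_+\cup\Sigma_-$, split $[h]=[h]_++[h]_-$ according to support. For $\tilde h(z)=h(1/z)$ we have
$$[\tilde h]_\pm(z)=-[h]_\mp(1/z).\tag{6.1}$$

*Step 1: the Cartan relations.* (R1) is clear. By (3.6),
$$\Phi_i(z)B_j^\pm(w)=g_{ij}(z/w)\,g_{\tau i,j}(1/(zw))\,B_j^\pm(w)\Phi_i(z).\tag{6.2}$$
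Expanding at $z=0$ gives (R2).

*Step 2: equal signs.* The $B_i^+$ satisfy (H1) and (H2). In a product of currents $B^-_i(z)$, move every $\psi$ to the right. The result is the corresponding product of the $f_{\tau i}(1/z)$, times a factor that does not depend on the order of the currents. Indeed each pair contributes $g_{i,\tau j}(1/(zw))$, which is symmetric in $(i,z)$ and $(j,w)$. So the $B_i^-$ also satisfy (H1) and (H2).

*Step 3: opposite signs.* We have
$$B_i^\pm(z)B_j^\mp(w)=g_{ij}(z/w)B_j^\mp(w)B_i^\pm(z)+\delta_{j,\tau i}\,\frac{\delta(zw)\rho_i(1/z)}{q-q^{-1}}\,[\Phi_i]_\pm(z).\tag{6.3}$$
For the upper signs this follows from (3.6) and (3.7). For the lower signs, exchange $(i,z)$ and $(j,w)$, and use (6.1) and the identity $g_{i,\tau i}(z^2)\rho_i(z)=\rho_i(1/z)$.

Summing over signs gives (H1) for $j\ne\tau i$. For $j=\tau i$ use
$$\delta(zw)[\Phi_i](z)=\delta(zw)\big(\Phi_{\tau i}^0(w)-\Phi_i^0(z)\big).$$
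If $\tau i\neq i$, this gives (R4), since $\mathbb K_{\tau i}\Theta_i=-\Phi_i^0$. If $\tau i=i$, both sides of (R5) become
$$\frac{q\,\delta(zw)}{q-q^{-1}}(w-z)\big(\Phi_i^0(w)-\Phi_i^0(z)\big).$$

*Step 4: the Serre relations.* Let $c_{ij}=-1$, so that $j\neq\tau i$. Put $g(x)=g_{ij}(x)=(qx-1)/(x-q)$. Then
$$1-[2]g(x_2)+g(x_1)g(x_2)=\frac{(q-q^{-1})(q^2x_2-x_1)}{(x_1-q)(x_2-q)}.\tag{6.4}$$
Split $\mathbb S_{ij}$ according to the signs attached to $w_1,w_2,z$. If the three signs are equal, the component vanishes by Step 2.

Suppose $w_1,w_2$ have one sign and $z$ has the other. Move $B_j(z)$ to the right using (6.3). By (6.4), the component is a regular function times $\operatorname{Sym}\big((q^2w_1-w_2)B_i^\pm(w_1)B_i^\pm(w_2)\big)B_j^\mp(z)$. It vanishes by (H1).

Now let $a=B_i^\pm(w_1)$, $b=B_i^\mp(w_2)$ and $c=B_j^\pm(z)$. By (6.3), $ba=\kappa\, ab+d$ and $bc=\gamma\, cb$, where
$$\kappa=g_{ii}(w_2/w_1),\qquad\gamma=g(w_2/z),\qquad d=\eta_i\frac{\delta(w_1w_2)\rho_i(1/w_2)}{q-q^{-1}}[\Phi_i]_\mp(w_2).$$
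The component $abc+bac-[2](acb+bca)+cab+cba$ therefore equals
$$(\gamma+\kappa\gamma-[2])\,acb+(1+\kappa-[2]\kappa\gamma)\,cab+dc+(1-[2]\gamma)\,cd .$$
Its first two terms add up to
$$\frac{[2](q^2-1)w_2}{(q^2w_2-w_1)(w_2-qz)}\big((qz-w_1)ac+(qw_1-z)ca\big)b,$$
which is zero by (H1). If $\tau i\ne i$, then $d=0$, and (R3) is proved.

Let $\tau i=i$, and put $J=(w-qz)(1-qwz)$. By (6.2) and (6.4), the last two terms add up to $\delta(w_1w_2)[\Omega^\pm]_\mp(w_2)/(q-q^{-1})$, where
$$\Omega^\pm(w)=(q^2-1)z(1-w^2)J^{-1}B_j^\pm(z)\Phi_i(w).$$
We have $\Omega^\pm(1/w)=-\Omega^\pm(w)$. By (6.1), the component with $w_1,w_2$ exchanged supplies the other half $[\Omega^\pm]_\pm(w_2)$. With $\Omega=\Omega^++\Omega^-$ we get
$$\mathbb S_{ij}=\frac{\delta(w_1w_2)}{q-q^{-1}}[\Omega](w_2)=-\frac{\delta(w_1w_2)}{q-q^{-1}}\operatorname{Sym}\Omega^0(w_2).$$

It remains to compare this with (R6). By (6.2),
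$$[\Theta_i(w),B_j(z)]_{q^{-2}}=(q-q^{-1})\big([2]w-z(1+w^2)\big)J^{-1}B_j(z)\Theta_i(w),$$
$$[B_j(z),\Theta_i(w)]_{q^{-2}}=(q-q^{-1})z\big([2]wz-1-w^2\big)J^{-1}B_j(z)\Theta_i(w).$$
At $w_2=w$ and $w_1=w^{-1}$, the fraction under $\operatorname{Sym}$ in (R6) is therefore
$$-(q-q^{-1})z(1-q^{-2}w^2)J^{-1}B_j(z)\Theta_i(w).$$
Multiplying by $\mathbb K_i=-q$ and using (5.3) gives $\Omega^0(w)$. This proves (R6). ∎

## 7. Proof of the Theorem

**Part 1.** The fixed locus $Z^{\mathbb T}$ is $M(U)^{\mathbb T}\times M(U)^{\mathbb T}$. By localization, and the Künneth formula and duality for quiver varieties [N01, §7], we have $K(Z)\otimes\mathbb F=\operatorname{End}_{\mathbb F}\mathbb V$. The relations hold there by Propositions 5.3 and 6.1. So they hold in $K(Z)$ modulo torsion.

**Part 2.** Choose a generic cocharacter of $\mathbb T$ that contracts $M_0$ to $0$. The Białynicki-Birula decomposition filters $M^\sigma$ by attracting sets and $\mathfrak L$ by repelling sets. Each piece is an equivariant affine bundle over a component of $M(U)^{\mathbb T}$, so its K-group is free.

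Let $X'\subset X$ be consecutive closed sets of either filtration. In the exact sequence
$$K(X')\to K(X)\to K(X\setminus X')\to0,$$
the first map is injective after tensoring with $\mathbb F$, by localization. Since $K(X')$ is free by induction, the map is injective and $K(X)$ is free. Thus both modules are free, of rank $\dim\mathbb V$. Torsion elements of $K(Z)$ act on them by zero, so the relations hold on them.

**Part 3.** This is a generic irreducibility argument like that of [ALPV]. Let $\mathcal A\subset\operatorname{End}\mathbb V$ be the span of the image of $\Psi_u$. Since $B_i^+$ and $B_i^-$ have disjoint finite supports, $\mathcal A$ contains the coefficients of each.

The part of $\Phi_i'/\Phi_i$ with poles in $\Sigma_+$ is $\psi_i'/\psi_i$. So $\psi_i(z)/\psi_i(0)$ has coefficients in $\mathcal A$. Its value at $\infty$ is $q^{-2r_i}$, and $\psi_i(0)=q^{r_i}$ is a polynomial in this operator.

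Hence $\mathcal A$ contains the coefficients of $\psi_i$, $e_i$ and $f_i$. Generic standard modules are simple [N01, Theorem 14.1.2], so $\mathcal A=\operatorname{End}\mathbb V$ by Burnside's theorem.

**Part 4.** Let $\mathbf U^>$ be the $\mathbb C(q)$-algebra defined by (H1) and (H2). Choose a basis of it consisting of monomials, and let $b_\alpha$ be the same monomials in the $B_{i,r}$. By (R2), the $\Theta_{i,m}$ and $\mathbb K_i$ can be moved to the right. The right sides of (R4)–(R6) have lower degree in $B$ than the left sides. So every $x\in\mathbf U^\imath$ can be written as
$$x=\sum_\alpha b_\alpha\theta_\alpha,$$
where the $\theta_\alpha$ are polynomials in the $\Theta_{i,m}$ $(i\in I)$ and the $\mathbb K_i^{\pm1}$ $(i\in I_+)$.

Suppose $x\neq0$. Among the weights of the $b_\alpha$ with $\theta_\alpha\neq0$, choose one, $\beta$, of maximal height $n$.

Take $u\geq\beta$, and decompose $U$ into irreducible summands $U_m$ according to $T$. Each summand has a colour $i\in I$. The components $v=0$ and $v=\alpha_i$ of $M(U_m)$ are points, and they form a Hecke pair. Let $y_m$ be the character of $L$ on this pair. The $y_m$ are algebraically independent over $\mathbb C(q)$.

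Let $F_0\in M(U)$ be the point with $v=0$. Choose summands $U_1,\dots,U_n$ whose colours add up to $\beta$. Let $F_1$ be the isolated fixed point obtained from $F_0$ by raising each of them once. We compute the matrix coefficient of $x$ from $F_0$ to $F_1$.

By the maximality of $n$, only the $b_\alpha$ of weight $\beta$ contribute, and only through the terms $e_i$ of (5.2). By localization, the coefficient of $e_{i_1}(z_1)\cdots e_{i_n}(z_n)$ is a sum of nonzero terms. There is one for each ordering $\nu$ of the $n$ summands that matches the colours. Relation (H1) fixes the ratios of these terms, so the sum is
$$\lambda\sum_\nu\prod_k\delta(z_k/y_{\nu(k)})\prod_{k<l}\frac{y_{\nu(k)}-q^{c_{i_ki_l}}y_{\nu(l)}}{y_{\nu(k)}-y_{\nu(l)}},$$
with $\lambda\ne0$ independent of the word. This is $\lambda$ times the Feigin–Odesskii shuffle map $\Upsilon$, which is injective on $\mathbf U^>$ [NT]. The coefficient of $x$ is thus
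$$\lambda\sum_{\operatorname{wt}b_\alpha=\beta}\Upsilon(b_\alpha)(y_1,\dots,y_n)\;\theta_\alpha|_{F_0},\tag{7.1}$$
and the $\Upsilon(b_\alpha)$ are linearly independent over $\mathbb C(q)$.

At $F_0$ we have $\mathbb K_i=-q^{u_i-u_{\tau i}}$ for $i\in I_+$. Choose the differences $u_i-u_{\tau i}$ so that some $\theta_\alpha$ in (7.1) remains a nonzero polynomial in the $\Theta_{i,m}$. Up to a constant in $\mathbb C(q)$, the coefficient of $z^r$ in $\log\Theta_i(z)|_{F_0}$ is
$$\frac{1-q^{-2r}}r\Big(\sum_{m\text{ of colour }\tau i}y_m^r-q^{2r}\sum_{m\text{ of colour }i}y_m^{-r}\Big).$$
Any given finite set of these elements is algebraically independent over $\mathbb C(q)(y_1,\dots,y_n)$ once all $u_i$ are large. For such $u$, the sum (7.1) is nonzero, and so $\Psi_u(x)\neq0$. ∎
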